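\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bc}{\mathbf c}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diver}{div}
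\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title[Failure of the Stokes conjecture for waves with cavities]
{Failure of the Stokes conjecture for gravity water waves with cavities and the optimal lower bound for the crest angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 76B15, 76B10}

\begin{document}

\begin{abstract}
Stokes conjectured in 1880 that the surface of a steady irrotational gravity wave has a corner of angle $2\pi/3$ at a stagnation point. The proofs of Amick, Fraenkel, and Toland and of Plotnikov concern waves with no air below the surface. The geometric proof of V\u{a}rv\u{a}ruc\u{a} and Weiss, and its recent extension by Du, Yang, and Zhang, assume that the air region has locally finitely many components and that the stream function has the same value on all of them.

In this paper, we show that for the Euler equations the conjecture is false without a topological hypothesis. Let $\alpha_*=2\arctan\sqrt{4\sqrt6-9}\approx83.5^\circ$. For every $\alpha\in(\alpha_*,2\pi/3)$ we construct, near a stagnation point, a steady irrotational flow whose surface has a symmetric corner of angle exactly $\alpha$. The pressure vanishes on the whole boundary and is positive in the fluid. The boundary is analytic except at the crest, where a sequence of cavities accumulates. The range of angles is optimal from below: a symmetric crest at which the fluid has positive density has angle greater than $\alpha_*$. We also prove that the Stokes angle is forced whenever the cavities have density zero at the corner.
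\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A steady gravity wave may have a point on its surface where the water is at rest relative to the wave. The shape of the surface near such a point has been studied since the work of Stokes. We first recall the problem and the known proofs of his conjecture, and then single out the hypothesis with which this paper is concerned.

\subsection{The water wave problem and the Stokes conjecture}

Consider a steady, incompressible, irrotational planar flow in a region $D$. Let $x_1$ be the horizontal coordinate and $x_2$ the depth below the stagnation level, and choose units in which the gravitational acceleration is $1/2$. The velocity $v$ and the pressure $P$ satisfy
\begin{equation}\label{eq:euler}
\left\{\begin{aligned}
(v\cdot\nabla)v+\nabla P&=\tfrac12(0,1),&\diver v=\operatorname{curl}v&=0&&\text{in }D,\\
v\cdot\mathbf n&=0,&P&=0&&\text{on }\partial D.
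\end{aligned}\right.
\end{equation}
With a stream function $u$, so that $v=(u_{x_2},-u_{x_1})$, Bernoulli's law reads $P=\frac12(x_2-|\nabla u|^2)$. The system becomes
\begin{equation}\label{eq:problem}
\left\{\begin{aligned}
\Delta u&=0&&\text{in }D,\\
u&\text{ is locally constant}&&\text{on }\partial D,\\
|\nabla u|^2&=x_2&&\text{on }\partial D.
\end{aligned}\right.
\end{equation}
We write $z=x_1+ix_2$ and $B_r=\{|z|<r\}$, and place the stagnation point at the origin.

\begin{definition}[Steady flow]\label{def:flow}
A \emph{steady flow} in $B_{r_0}$ consists of an open set $D\subset B_{r_0}\cap\{x_2>0\}$ with $0\in\partial D$ and a harmonic function $u$ in $D$ with the following properties. The gradient $\nabla u$ extends continuously to $B_{r_0}\cap\overline D$. Near each point of $B_{r_0}\cap\partial D\setminus\{0\}$, the set $D$ is one side of a $C^1$ curve on which \eqref{eq:problem} holds.
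\end{definition}

\begin{definition}[Crest]\label{def:crest}
Let $0<\theta_-<\theta_+<\pi$. A steady flow has a \emph{crest} with directions $\theta_\pm$ if $\partial D$ contains two arcs that issue from the origin, are $C^1$ up to it, and are tangent to the rays $\arg z=\theta_\pm$, and if near the origin $D$ lies in the curvilinear sector $\mathcal W$ between them. The two arcs form the \emph{surface}, and the components of $\mathcal W\setminus\overline D$ are the \emph{cavities}. The \emph{crest angle} is $\theta_+-\theta_-$. The crest is \emph{symmetric} if $\theta_++\theta_-=\pi$, and it has \emph{positive density} if $\liminf_{r\to0}r^{-2}|D\cap B_r|>0$.
\end{definition}

Stokes \cite{St80} argued from a homogeneous approximation of $u$ that the crest is symmetric with angle $2\pi/3$. For symmetric monotone waves without cavities this was proved by Amick, Fraenkel, and Toland \cite{AFT82} and by Plotnikov \cite{P82}, using Nekrasov's integral equation.

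\subsection{The geometric approach and its topological hypothesis}

V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11} removed symmetry and monotonicity. They studied the normalized problem
\begin{equation}\label{eq:normalized}
u\ge0,\qquad \Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|^2=x_2\ \text{ on }\partial\{u>0\},
\end{equation}
in which $u$ vanishes on every component of the air.

\begin{theorem}[cf. Theorem A in \cite{VW11}]\label{thm:VW}
Let $u$ be a weak solution of \eqref{eq:normalized} in the sense of \cite{VW11}, with $|\nabla u|^2\le x_2^+$. If $\{u=0\}$ has locally finitely many components, then near each stagnation point the free boundary consists of two $C^1$ graphs that form a symmetric corner of angle $2\pi/3$.
\end{theorem}

Much later work has weakened the gradient bound. Cusps were excluded under weaker growth conditions in \cite{McC25,DPY26}. Du, Yang, and Zhang \cite{DYZ26} then derived the bound $|\nabla u|^2\le Cx_2^+$ from the domain variation identity, using the Hopf differential method of De~Philippis, Hirsch, and Nahon \cite{DHN26}. Their proof of the Stokes corner still assumes that the air has locally finitely many components.

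For the physical problem \eqref{eq:problem}, this hypothesis has a second function. If the boundary is connected near the stagnation point, then one may subtract a constant and assume that $u$ vanishes on it. Otherwise nothing in \eqref{eq:euler} relates the values of $u$ on different components. The question is therefore whether the Euler equations alone determine the crest angle.

Without gravity, flows with many cavities at a common pressure are classical. We mention the hollow vortex arrays of \cite{BSS76,CG11} and their study by Eremenko and Lundberg \cite{EL15} and Traizet \cite{T15}. With gravity, Chen, Varholm, Walsh, and Wheeler \cite{CVWW24} constructed solitary waves that carry a hollow vortex. We know of no earlier steady irrotational gravity flow with a crest in the sense of Definition~\ref{def:crest} whose angle differs from $2\pi/3$.

\section{Main results and ideas of the proof}

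\subsection{Main results}

Set
\begin{equation}\label{eq:alphastar}
\alpha_*=2\arctan\sqrt{4\sqrt6-9}\approx83.5^\circ .
\end{equation}
Our first result shows that every angle between $\alpha_*$ and the Stokes angle occurs.

\begin{maintheorem}[Failure of the Stokes conjecture]\label{thm:I}
For every $\alpha\in(\alpha_*,2\pi/3)$ there is a steady flow $(D,u)$ with a symmetric crest of angle $\alpha$ and of positive density. The set $D$ is connected, $D$ and $u$ are even in $x_1$, and the following hold near the origin.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The surface is a graph $x_2=g(|x_1|)$, where $g$ is increasing, analytic away from $0$, and $C^1$ up to $0$, with $g(0)=0$ and $g'(0)=\cot(\alpha/2)$.
\item The rest of $\partial D$ is a sequence of pairwise disjoint analytic Jordan curves. They bound the cavities and accumulate only at the origin.
\item The function $u$ is zero on the surface, positive in $D$, and equal to a positive constant on the boundary of each cavity.
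\item The strong Bernstein estimate $|\nabla u|^2<x_2$ holds in $D$. Equivalently, the pressure is positive.
\end{enumerate}
\end{maintheorem}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.15]
\fill[black!15] (0,0)--(3.3,-2.8)--(-3.3,-2.8)--cycle;
\draw[thick] (-3.3,-2.8)--(0,0)--(3.3,-2.8);
\draw[dashed] (-3.3,0)--(3.3,0);
\foreach \a/\w in {2.35/7,1.82/4.8,1.45/3.4,1.18/2.5,0.98/1.9,0.83/1.4,0.71/1.1,0.61/0.9,0.53/0.7,0.465/0.55,0.41/0.45,0.365/0.4,0.325/0.35,0.29/0.3}
 \draw[white,line width=\w pt,line cap=round]
 plot[domain=-0.3:0.3,samples=25] ({2*\a*\x},{-\a*(1+\x*\x)});
\fill (0,0) circle (1.3pt);
\node[right] at (3.3,0) {\small $x_2=0$};
\node at (2.15,-2.35) {\small $D$};
\end{tikzpicture}
\caption{The flow of Theorem~\ref{thm:I}, with depth increasing downward. The white arcs are cavities.}
\end{figure}

Our second result shows that the cavities must occupy a definite fraction of the area, and that the constant $\alpha_*$ cannot be lowered.

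\begin{maintheorem}[Constraints on the crest angle]\label{thm:II}
Let $(D,u)$ be a steady flow with a crest with directions $\theta_\pm$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $|B_r\cap(\mathcal W\setminus D)|=o(r^2)$ as $r\to0$, then the crest is symmetric with angle $2\pi/3$.
\item If the crest has positive density, then $\max|\theta_\pm-\pi/2|>\alpha_*/2$.
\end{enumerate}
Consequently, a number $\alpha<2\pi/3$ is the angle of a symmetric crest of positive density if and only if $\alpha>\alpha_*$.
\end{maintheorem}

\begin{remark}
The flows of Theorem~\ref{thm:I} have an isolated surface stagnation point, a symmetric monotone surface, a positive stream function, and the sharp gradient bound. Extended by constants to the air, $u$ is Lipschitz and satisfies the domain variation identity of \cite{VW11,DYZ26} with $\chi_D$ in place of $\chi_{\{u>0\}}$. What fails is the identity $u\Delta u=0$, on which the Weiss monotonicity formula rests.
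\end{remark}

\begin{remark}
We state the limits of these results. Like Theorem~\ref{thm:VW}, they are local; we do not construct a periodic wave. Our flows solve \eqref{eq:problem} but not \eqref{eq:normalized}, since $u$ has nonzero values on the cavities, so they do not decide whether the topological hypothesis is needed for \eqref{eq:normalized}. We also leave open whether crest angles in $(2\pi/3,\pi)$ occur.
\end{remark}

\subsection{Ideas of the proof}

A thin jet at zero pressure follows a trajectory of free fall (see, for example, \cite{KG73}). The trajectories with apex on the vertical axis foliate the sector $|x_1|<x_2$. We fill a smaller central sector with thin jets along these parabolas, running alternately to the left and to the right. The gaps between the jets are the cavities. On each side of the central sector lies a sector of pure fluid, where the complex velocity is close to a multiple of $z^{1/2}$.

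The jets are joined to the pure fluid by an explicit flow obtained from the classical hodograph method \cite{BZ57}. If $\mathcal M$ is an automorphism of the unit disk, then the complex velocity $f=\mathcal M(e^{i\zeta})$ and the map $dz=\mathrm{const}\cdot d\zeta/(1-f^2)$ describe, without gravity, a uniform stream that exchanges fluid with a periodic row of opposed jets. Matching this flow to both sectors gives one equation for the width of the central sector. It is solvable for all $\alpha\in(\alpha_*,2\pi/3)$.

To obtain an exact solution, we let the relative spacing of the jets tend to zero very quickly at the crest and apply a fixed point theorem. Two devices make this possible without inverting a linearized operator. First, the direction of each jet is controlled by the position of one pole in the parameter plane, and this dependence is diagonal. Second, we look for corrections that vanish to a high order $j$ at the crest. Recovering $z$ from $dz$ then gains a factor $j^{-1/2}$, which dominates all other large scale constants. The resulting map is injective because positive pressure makes each cavity convex relative to the parabolas.

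For Theorem~\ref{thm:II}, we average the momentum flux tensor over scales. Part (i) follows from the Hopf differential equation of \cite{DYZ26}. For part (ii) we use the positivity of the tensor and test the momentum equation with an explicit vector field normal to the parabolas. The same polynomial $3-6\lambda^2-5\lambda^4$ appears in this test and in the matching equation, which is why the two theorems meet at $\alpha_*$.

\section{The hodograph formulation}

We fix $\alpha\in(\alpha_*,2\pi/3)$ until the end of Section~\ref{sec:proofI}.

\subsection{The limiting profile}

On the sector $|x_1|<x_2$ we use the coordinates
\begin{equation}\label{eq:foliation}
z=a\bigl(2\lambda+i(1+\lambda^2)\bigr),\qquad a>0,\quad|\lambda|<1 .
\end{equation}
The \emph{leaves} $a=\mathrm{const}$ are parabolas with apex $ia$. Their inclination is
\[
\gamma(z)=\arctan\lambda=\tfrac12\arcsin(x_1/x_2),
\]
and their curvature is $\cos\gamma/(2x_2)$. Let $\lambda_*\in(0,1)$ be the root of $3-6\lambda^2-5\lambda^4$. Then $\lambda_*^2=(2\sqrt6-3)/5$ and $\tan(\alpha_*/2)=2\lambda_*/(1+\lambda_*^2)$. Thus the rays $\lambda=\pm\lambda_*$ bound the vertical sector of angle $\alpha_*$.

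\begin{lemma}\label{lem:matching}
Put $\beta=\alpha/2$. There is $\beta_1\in(0,\alpha_*/2)$ such that, with $\gamma_0=\frac12\arcsin\tan\beta_1$,
\begin{equation}\label{eq:matching}
\cos\beta\,\sin(3\beta-2\beta_1+\gamma_0)=\cos\beta_1\,\sin(\beta_1+\gamma_0).
\end{equation}
\end{lemma}

\begin{proof}
For $\beta_1=0$ the left side is positive and the right side is zero. For $\beta_1=\alpha_*/2$ we have $\tan\gamma_0=\lambda_*$. The function $t\mapsto\cos t\,\sin(3t-2\beta_1+\gamma_0)$ is then positive and strictly log-concave on $[\beta_1,\pi/3]$. Its logarithmic derivative at $t=\beta_1$ is
\[
3\cot(\beta_1+\gamma_0)-\tan\beta_1
=\frac{3(1-\lambda_*^2)}{\lambda_*(3+\lambda_*^2)}-\frac{2\lambda_*}{1+\lambda_*^2}=0 .
\]
It is therefore strictly decreasing, and the left side of \eqref{eq:matching} is smaller than the right side. The intermediate value theorem gives $\beta_1$.
\end{proof}

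Set $\theta_0=\pi/2-\beta$, $\theta_1=\pi/2-\beta_1$, and $\nu=(\theta_1-\theta_0)/\pi\in(0,1/3)$. For $\im\zeta\ge0$ define
\[
z_0=e^{i\theta_1}\zeta^{-\nu},\qquad
f_0=\sqrt{\sin\theta_0}\,e^{-3i\theta_0/2}z_0^{1/2},\qquad
b=\Bigl(\frac{\sin\theta_0}{\sin\theta_1}\Bigr)^{1/2}e^{i(\gamma_0+\theta_1/2-3\theta_0/2)} .
\]
The map $z_0$ sends $\infty$ to the origin, the negative axis to the ray $\arg z=\theta_0$, and the positive axis to the ray $\arg z=\theta_1$, on which $\gamma=\gamma_0$. We have $0<|b|<1$ and
\begin{equation}\label{eq:profile}
\begin{aligned}
&|f_0|^2=\im z_0,\quad f_0z_0'>0&&\text{for }\zeta<0,\\
&f_0/b=\sqrt{\im z_0}\,e^{-i\gamma_0}&&\text{for }\zeta>0 .
\end{aligned}
\end{equation}
Equation \eqref{eq:matching} says that $e^{i(\theta_1-\gamma_0)}(1-b^2)=i\kappa$ with $\kappa$ real. Since $\re(1-b^2)>0$ and $0<\theta_1-\gamma_0<\pi/2$, we have $\kappa>0$. Hence
\begin{equation}\label{eq:imaginary}
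(1-b^2)f_0z_0'/b=-i\kappa\nu\,\zeta^{-1}|z_0|\sqrt{\im z_0}\qquad\text{for }\zeta>0 .
\end{equation}

\subsection{The oscillating factor}

Let $j$ be a large integer, and set
\[
M=40j,\qquad \omega=|\zeta|^{-j-1/2},\qquad \delta=|\zeta|^{-M},\qquad U_r=\{\im\zeta\ge0,\ |\zeta|\ge r\}.
\]
Here $\omega$ will be the size of the corrections and $\delta$ the relative spacing of the jets. We shall choose $j$ first, then two constants $A$ and $K$, and finally a radius $R$. We use the following conventions.
\begin{itemize}[leftmargin=*]
\item Constants $C_0$ depend only on $\alpha$.
\item Constants $C_1,c_1$, and those implicit in $O_1$ and $\asymp$, may also depend on $j$.
\item Constants $C$, and those implicit in $O$, may also depend on $A$ and $K$.
\end{itemize}
No constant depends on $R$, and all statements are made for sufficiently large $R$.

Let $\mathcal M(w)=(w+b)/(1+\bar bw)$, and write $\mathcal M(e^{it})=e^{i\Lambda(t)}$. Then $\Lambda$ is an increasing analytic diffeomorphism of $\R$ with $\Lambda(t+2\pi)=\Lambda(t)+2\pi$. Put $U^\circ=U_R\cap\{\arg\zeta\ge\delta^{1/2}\}$.

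\begin{lemma}\label{lem:B}
There is a holomorphic function $\cB$ on $U_{R/2}$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item On the negative axis $|\cB|=|b|$. In $U^\circ$ we have $|\cB-b|\le\delta$, and $|\zeta\cB'|\le\delta$ for $\re\zeta\le0$.
\item For $|\arg\zeta|<c_1\delta$ we have $\cB=e^{i\Theta}$, where $\Theta$ is holomorphic, real on the axis, and
\[
\Theta=\Lambda(\zeta^M)+O_1(\delta^3),\qquad |\Theta'|\asymp(|\zeta|\delta)^{-1}.
\]
Moreover, $\Theta'>0$ on the axis.
\item $\log|\cB|\le-c_1\min\{1,\delta^{-1}\arg\zeta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le\eta\le1$ be a smooth function of $\arg\zeta$, equal to $1$ for $\arg\zeta\le\pi/(4M)$ and to $0$ for $\arg\zeta\ge\pi/(2M)$. Set $\cB_0=\mathcal M(\eta\exp(i\zeta^M))$. The function $-\partial_{\bar\zeta}\cB_0/\cB_0$ is supported where $\eta$ is not constant, and there $|\exp(i\zeta^M)|\le\exp(-|\zeta|^M/2)$. Let $\varphi$ be its product with a cutoff that vanishes for $|\zeta|<R/4$ and equals $1$ for $|\zeta|>R/3$. Put
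\[
\mathfrak r_1(\zeta)=\frac1\pi\int_{\C}\Bigl(\frac s\zeta\Bigr)^{4M}\frac{\varphi(s)}{\zeta-s}\,dA(s),\qquad
\mathfrak r(\zeta)=\mathfrak r_1(\zeta)-\overline{\mathfrak r_1(\bar\zeta)} .
\]
Then $\partial_{\bar\zeta}\mathfrak r=\varphi$ in $U_{R/2}$. Also, $\mathfrak r$ is holomorphic near the real axis and imaginary on it, and $|\mathfrak r|+|\zeta||\nabla\mathfrak r|\le\delta^3$. Take $\cB=\cB_0e^{\mathfrak r}$. The assertions follow from these bounds and from $|\eta\exp(i\zeta^M)|\le\exp(-\delta^{-1}\arg\zeta)$.
\end{proof}

Define the points $p_k^0\ge3R/4$ by $\Theta(p_k^0)=k\pi$, and put
\[
\delta_k=\delta(p_k^0),\qquad h_k=c_1p_k^0\delta_k,\qquad Q_k(n)=\{|\zeta-p_k^0|<nh_k\}.
\]
Then $p_{k+1}^0-p_k^0\asymp h_k$. We take $c_1$ so small that the disks $Q_k(4)$ are disjoint, lie in the region of Lemma~\ref{lem:B}(ii), and satisfy $|\Theta-k\pi|<\pi/4$ and $|\sin\Theta|\asymp|\zeta-p_k^0|/h_k$ there. By Lemma~\ref{lem:B},
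\begin{equation}\label{eq:Ustar}
|1-\cB^2|\asymp1\qquad\text{in }U^*:=U_R\setminus\textstyle\bigcup_kQ_k(1/4).
\end{equation}
Let $0\le\chi_k\le1$ be a smooth function on $\R$, equal to $1$ in $Q_k(1/2)$ and supported in $Q_k(3/4)$, with $|\chi_k'|\le8/h_k$. Let $\psi$ be a smooth function of $|\zeta|/R$ that vanishes for $|\zeta|\le3R$ and equals $1$ for $|\zeta|\ge4R$.

\subsection{Two linear problems}

For a real function $\varphi$ on $\R$ that vanishes near $0$, set
\[
\cS_N\varphi(\zeta)=\frac1{\pi i}\int_\R\Bigl(\frac s\zeta\Bigr)^N\frac{\varphi(s)}{s-\zeta}\,ds .
\]
This function is holomorphic in the upper half plane and has real part $\varphi$ on $\R\setminus\{0\}$. For a function $\varphi$ on a subset of $U_R$, let $\|\varphi\|$ be the least constant such that $\hat\varphi=\zeta^j\varphi$ satisfies
\[
|\hat\varphi(\zeta)|\le\|\varphi\|\,|\zeta|^{-1/2},\qquad
|\hat\varphi(\zeta)-\hat\varphi(\zeta')|\le\|\varphi\|\,|\zeta|^{-1}|\zeta-\zeta'|^{1/2}\quad\text{if }|\zeta-\zeta'|\le|\zeta|/2 .
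\]
If $\|\varphi\|\le C_0$, then $|\varphi|\le C_0\omega$ and
\begin{equation}\label{eq:holder}
|\varphi(\zeta)-\varphi(\zeta')|\le C_1\omega\,(|\zeta-\zeta'|/|\zeta|)^{1/2}\qquad\text{if }|\zeta-\zeta'|\le|\zeta|/2.
\end{equation}
Suppose also that $\varphi$ is defined on the real axis, and that $\Xi$ is a smooth map depending only on $\alpha$, with $\Xi(0)=0$. Writing $\Xi(\varphi)=\widetilde\Xi(\varphi)\varphi$ and using \eqref{eq:holder}, we get
\begin{equation}\label{eq:composition}
\|\Xi(\varphi)\|\le C_0\|\varphi\| .
\end{equation}
The next two lemmas are proved in Appendix~\ref{app:linear}.

\begin{lemma}\label{lem:schwarz}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\varphi=0$ on $[-R,R]$, then $\|\cS_j\varphi\|\le C_0\|\varphi\|$.
\item Let $0\le N\le M$ and $\varphi=\sum_k\varphi_k$, where $\varphi_k$ is supported in $Q_k(1)$ and
\[
\|\varphi_k\|_{L^1}\le h_k(p_k^0)^{-N-1/2}.
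\]
Then $|\cS_N\varphi|\le C_1|\zeta|^{-N}$ in $U_R\setminus\bigcup_kQ_k(2)$. The function $\cS_N\varphi-\cS_0\varphi_k$ extends holomorphically to $Q_k(3)$, is imaginary on the axis there, and obeys the same bound.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:strip}
Let $\ell_0,\ell_\pi$ be compactly supported real functions on $[0,\infty)$, and let $n$ be a real function on $[0,\pi]$. Assume that $\Lip\ell_0$, $\Lip\ell_\pi$, $\sup|\ell_\pi-\ell_0|$, and $\|n\|_{C^{1/2}}$ are at most $\varepsilon$. There is a unique holomorphic function $\Psi$ on the half strip $\{s+i\sigma:s>0,\ 0<\sigma<\pi\}$, of class $C^{1/2}$ up to the boundary and tending to zero as $s\to\infty$, such that
\[
\re\Psi(s)=\ell_0(s),\qquad\re\Psi(s+i\pi)=\ell_\pi(s),\qquad \im\Psi(i\sigma)-n(\sigma)\text{ is constant}.
\]
It satisfies
\[
\Bigl|\Psi(s+i\sigma)-\ell_0(s)-\frac i\pi\int_s^\infty(\ell_\pi-\ell_0)\Bigr|\le C_0\varepsilon .
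\]
\end{lemma}

\section{Construction of the conformal map}

We construct a map $z(\zeta)$ onto the right half of the fluid and a complex velocity $f(\zeta)$. The negative axis will be sent to the surface. Short intervals $S_k$ near the points $p_k^0$ will be sent to the cross sections of the jets on the vertical axis. The gaps between them will be sent to the cavity walls.

\subsection{The unknowns}

Call $k$ \emph{active} if $p_k^0\ge5R$. Let $\cK$ be the set of all families consisting of a function $X=(X_1,X_2)\colon\{\zeta\in\R:|\zeta|\ge2R\}\to\R^2$ with $\|X\|\le1$ and, for each active $k$, of the following data:
\begin{itemize}[leftmargin=*]
\item numbers $\xi_k\in\R$ and $e_k\in\C$ with $|\xi_k|\le\delta_k^{1/4}$ and $|e_k|\le\delta_k^{1/2}$;
\item a real function $n_k$ on $[0,\pi]$ with $\|n_k\|_{C^{1/2}}\le\delta_k$;
\item real functions $y_{k,0},y_{k,\pi}$ on $[0,1]$ with
\begin{equation}\label{eq:y}
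\begin{gathered}
\Lip y_{k,0},\ \Lip y_{k,\pi}\le A,\qquad |y_{k,\pi}-y_{k,0}|\le A\delta_k,\\
|y_{k,0}(t)|+\delta_k^{-1}\Bigl|\int_0^t(y_{k,\pi}-y_{k,0})\Bigr|\le\delta_k^{3/4}e^{Kt}.
\end{gathered}
\end{equation}
\end{itemize}
The function $X$ is the large scale displacement of the boundary. The other data correct, respectively, the direction of the $k$th jet, its foot, its cross section on the axis, and the speed on its two sides. With the product of the topologies of locally uniform convergence, $\cK$ is nonempty, compact, and convex. We fix an element of $\cK$ and set $\xi_k=0$ for inactive $k$.

\subsection{The complex potential}

Let $\bc(z)=(x_1/x_2,\frac12\log x_2)$, and define $Z(\zeta)$ by $\bc(Z)=\bc(z_0)+X$. Put
\[
F_1=\cS_j[\psi X_2],\qquad H=\psi\,\bigl(\gamma_0-\gamma(Z)-\im F_1\bigr)\quad\text{on the positive axis}.
\]
By Lemma~\ref{lem:schwarz}(i) and \eqref{eq:composition}, $\|F_1\|+\|H\|\le C_0$. Define $p_k$ by
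\begin{equation}\label{eq:poles}
\Theta(p_k)=k\pi+H(p_k^0)+\xi_k .
\end{equation}
Then $|p_k-p_k^0|\le C_1h_k\,\omega(p_k^0)$. Let
\[
m^+(s)=\pi\sum_k\bigl(\mathbf 1_{\{s<p_k^0\}}-\mathbf 1_{\{s<p_k\}}\bigr),\qquad
m^-=-\mathbf 1_{\{s<0\}}\,\psi\,\im\log\frac{(1-b^2)\cB}{b(1-\cB^2)},
\]
and set
\[
G^0=i\cS_j[m^++m^-],\qquad W^0=\frac{(1-b^2)f_0z_0'\,\cB}{b\,(1-\cB^2)}\,e^{G^0}.
\]

\begin{lemma}\label{lem:potential}
We have $|G^0|\le C_0\omega$ in $U^\circ$ and $|G^0|\le C_1|\zeta|^{-j}$ in $U^*$. The function $W^0$ is real on the real axis for $|\zeta|\ge4R$. For active $k$, the function $(\zeta-p_k)W^0$ is holomorphic in $Q_k(2)$, and there
\begin{equation}\label{eq:residue}
(\zeta-p_k)W^0=(-1)^kq_k\bigl(1+O_1(|\zeta-p_k|/h_k)\bigr),\qquad
0<q_k\asymp\delta_k|z_0(p_k^0)|^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:B}(i) gives $\|m^-\|\le1$. The image of the $k$th term of $m^+$ under $i\cS_0$ is $\log\frac{\zeta-p_k^0}{\zeta-p_k}$. By Lemma~\ref{lem:schwarz}, $G^0=O_1(|\zeta|^{-j})$ outside the disks $Q_k(2)$. In $Q_k(3)$, the function $G^0$ differs from this logarithm by a holomorphic function of the same size that is real on the axis. This gives the bound in $U^*$.

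On the negative axis, $W^0$ is real by \eqref{eq:profile} and the choice of $m^-$. On the positive axis, \eqref{eq:imaginary} gives
\[
W^0=\frac{\kappa\nu|z_0|\sqrt{\im z_0}}{2\zeta\sin\Theta}\,e^{G^0},
\]
and $\im G^0=m^+\in\{0,\pm\pi\}$. Thus $W^0$ is real. The same formula and Cauchy's estimate in $Q_k(3)$ give \eqref{eq:residue}.

It remains to obtain a constant independent of $j$ in $U^\circ$. Set $\bar m=\Xi(H)$, where
\[
\Xi(x)=-\tfrac12\bigl[\Lambda^{-1}(x)-\Lambda^{-1}(0)+\Lambda^{-1}(\pi+x)-\Lambda^{-1}(\pi)\bigr].
\]
Then $\|\cS_j\bar m\|\le C_0$ by \eqref{eq:composition} and Lemma~\ref{lem:schwarz}(i). Divide the positive axis into the intervals
\[
I_l=\{s:-\pi/2\le\Lambda(s^M)-2\pi l<3\pi/2\}.
\]
Each carries two terms of $m^+$. On $I_l$ the function $s^M$ increases by $2\pi$, and its derivative is constant up to a factor $1+O_1(\delta)$. Hence \eqref{eq:poles} gives, for $k\in\{2l,2l+1\}$,
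\[
p_k-p_k^0=\frac{|I_l|}{2\pi}\Bigl[\Lambda^{-1}\bigl(k\pi+H(p_k^0)\bigr)-\Lambda^{-1}(k\pi)+O_1(\delta_k^{1/4})\Bigr].
\]
Since $\int_{I_l}m^+=-\pi\sum_k(p_k-p_k^0)$, and $H$ oscillates by $O_1(\delta^{1/2})$ on $I_l$, we obtain
\[
\Bigl|\int_{I_l}(m^+-\bar m)\Bigr|\le C_1\delta^{1/4}|I_l|,\qquad\int_{I_l}|m^+-\bar m|\le C_1|I_l| .
\]
For $\zeta\in U^\circ$, the kernel $s^j/(s-\zeta)$ is constant on $I_l$ up to a factor $1+O_1(\delta(s)^{1/2})$. Therefore
\[
|\cS_j[m^+-\bar m](\zeta)|\le C_1|\zeta|^{-j}\int_R^\infty\frac{s^{j-M/4}}{|s-\zeta|}\,ds\le C_1|\zeta|^{-j-1}\le\omega .\qedhere
\]
\end{proof}

\subsection{The jets}

Let $k$ be active, and set $Z_k=Z(p_k^0)+|z_0(p_k^0)|e_k$. Consider the arc of the leaf \eqref{eq:foliation} from its apex $ia_k$ to $Z_k$. Let $\phi_k=\int\sqrt{x_2}\,|dz|$ along this arc. Parametrize the arc as $\Pi_k(t)$, $0\le t\le1$, proportionally to this integral, and put $\tau_k=\frac12\log\im\Pi_k$ and $\vartheta_k=\arg\Pi_k'$. Then
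\begin{equation}\label{eq:parabola}
\Pi_k'=\phi_ke^{-\tau_k+i\vartheta_k},\qquad
\vartheta_k'=\tfrac12\phi_ke^{-3\tau_k}\cos\vartheta_k,\qquad
\vartheta_k(0)=0,\quad\vartheta_k(1)=\gamma(Z_k).
\end{equation}
The first two derivatives of $\tau_k$ and $\vartheta_k$ are bounded by $C_0$. Since $\beta_1>0$, we have $\phi_k\asymp|z_0(p_k^0)|^{3/2}$. Define
\[
L_k=\phi_k/q_k\asymp\delta_k^{-1},\qquad\epsilon_k=h_k/\cosh L_k,\qquad S_k=[p_k-\epsilon_k,p_k+\epsilon_k].
\]
The \emph{jet coordinate} $\varpi=s+i\sigma$ is given by
\[
\zeta=p_k+\epsilon_k\cosh\varpi,\qquad s\ge0,\quad0\le\sigma\le\pi .
\]
It covers the closed upper half plane, and $S_k=\{s=0\}$. The region $s\le L_k$ contains the upper half of $Q_k(3/4)$ and the region $s\le L_k-2$ lies in $Q_k(1/4)$. We have $|\zeta-p_k|\le2h_ke^{s-L_k}$, and $\varpi=L_k$ corresponds to $\zeta_k^*:=p_k+h_k$. We use the notation $\zeta_k^*$ for inactive $k$ as well.

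We first open each active pole $p_k$ into the interval $S_k$. Let $m^0$ equal $\pi/2$ on the left half of each $S_k$, $-\pi/2$ on its right half, and zero elsewhere. The image of its $k$th piece under $i\cS_0$ is $\log\bigl((\zeta-p_k)/\sqrt{(\zeta-p_k)^2-\epsilon_k^2}\bigr)$. Put
\[
G=G^0+i\cS_Mm^0,\qquad W=W^0e^{G-G^0},\qquad J_k=(-1)^kW\,\frac{d\zeta}{d\varpi}.
\]
Since $\epsilon_k/h_k$ is exponentially small in $1/\delta_k$, Lemma~\ref{lem:schwarz}(ii) gives $G-G^0=O_1(\delta)$ in $U^*$. Together with \eqref{eq:residue}, it also shows that $J_k$ is holomorphic in $\zeta\in Q_k(2)$, positive on the real axis, and
\begin{equation}\label{eq:J}
J_k=q_k\bigl(1+O_1(\delta_k+e^{s-L_k})\bigr)\qquad\text{for }s\le L_k .
\end{equation}

Next we prescribe the speed on the sides of the jet. For $\sigma\in\{0,\pi\}$ set
\[
T_{k,\sigma}=\tau_k+\frac\sigma{L_k}\vartheta_k'+y_{k,\sigma},\qquad
\ell_\sigma(s)=\chi_k(\zeta)\bigl(T_{k,\sigma}(s/L_k)-T_{k,0}(1)\bigr),
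\]
with $\ell_\sigma=0$ for $s\ge L_k$. By \eqref{eq:y}, Lemma~\ref{lem:strip} applies to $\ell_0,\ell_\pi,n_k$ with $\varepsilon=C\delta_k$. Let $\Psi_k$ be the resulting function, regarded also as a function of $\zeta$. Then $\Psi_k=\cS_0[\re\Psi_k]$, because both sides have the same real part on $\R$ and vanish at infinity. Define
\begin{equation}\label{eq:fz}
F=F_1+\cS_{M/2}\Bigl[\sum_k\re\Psi_k\Bigr],\qquad
f=f_0\frac{\cB}b\,e^F,\qquad
z'=\frac Wf=z_0'\,\frac{1-b^2}{1-\cB^2}\,e^{G-F}.
\end{equation}
Here $z$ is the primitive of $z'$ that tends to zero along the negative axis; the bound \eqref{eq:zprime} below shows that it exists.

In the upper half of $Q_k(2)$ write
\[
(-1)^kf=e^{\Psi_k+\cR_k},\qquad \cR_k=\log(f_0\cB/b)-ik\pi+F-\Psi_k,
\]
where the logarithm has imaginary part $\Theta-\gamma_0$ on the axis. Set
\begin{equation}\label{eq:jetdefs}
\begin{gathered}
d_k=\im(\Psi_k+\cR_k)\big|_{\zeta=p_k},\qquad
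\Omega_k=\Psi_k+\cR_k-\re\cR_k(p_k)+T_{k,0}(1)-id_k,\\
\tilde z_k(\varpi)=ia_k+\int_0^\varpi J_ke^{-\Omega_k}\,d\varpi\qquad(s\le L_k).
\end{gathered}
\end{equation}
Thus $e^{\Omega_k}$ is a constant multiple of $f$, normalized at the apex, and $\tilde z_k$ is the jet integrated from its own apex. At a fixed point, $\tilde z_k$ will coincide with $z$.

\begin{lemma}\label{lem:jet}
We have $F-F_1=O_1(\delta^{1/2})$ in $U^*$. For active $k$,
\begin{gather}
|\cR_k(\zeta)-\cR_k(\zeta')|\le C_1(|\zeta-\zeta'|/h_k)^{1/2}\quad\text{in the upper half of }Q_k(2),\label{eq:R}\\
d_k=\xi_k+O(\delta_k^{1/2}).\label{eq:defect}
\end{gather}
Moreover, with $t=s/L_k\in[0,1]$ and $\cE_k(t)=\delta_k^{3/4}e^{Kt}+e^{-L_k(1-t)/2}$,
\begin{equation}\label{eq:jetderivative}
\tilde z_k'(\varpi)=q_ke^{-\tau_k(t)+i\vartheta_k(t)}\bigl(1+O_1(\cE_k(t))\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $Y_k(t)=\frac{L_k}\pi\int_0^t(y_{k,\pi}-y_{k,0})$, so that $|Y_k(t)|\le C_1\delta_k^{3/4}e^{Kt}$. We have $\chi_k=1$ for $s\le L_k-2$. Lemma~\ref{lem:strip} therefore gives, for $s\le L_k$,
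\begin{equation}\label{eq:Psi}
\Psi_k=T_{k,0}(t)-T_{k,0}(1)+i\bigl[\vartheta_k(1)-\vartheta_k(t)+Y_k(1)-Y_k(t)\bigr]+O(\delta_k),
\end{equation}
and $\Psi_k=O(\delta_k)$ for $s\ge L_k-2$. On the sides, $|\re\Psi_k|\le C\delta_k(1+L_k-s)$ and $|d\zeta|\le2h_ke^{s-L_k}ds$. On $S_k$, $\Psi_k$ is bounded. Hence $\|\re\Psi_k\|_{L^1(\R)}\le C\delta_kh_k$.

Lemma~\ref{lem:schwarz}(ii) with $N=M/2$ now gives the bound for $F-F_1$. It also shows that $F-F_1-\Psi_k$ is holomorphic and $O_1(\delta_k^{1/2})$ in $Q_k(3)$. Together with Lemma~\ref{lem:B}(ii) and \eqref{eq:holder} for $F_1$, this proves \eqref{eq:R}.

By \eqref{eq:poles}, \eqref{eq:holder}, and the definition of $H$,
\begin{align*}
\im\cR_k(p_k)&=H(p_k^0)+\xi_k-\gamma_0+\im F_1(p_k^0)+O_1(\delta_k^{1/2})\\
&=\xi_k-\gamma(Z(p_k^0))+O_1(\delta_k^{1/2}).
\end{align*}
By \eqref{eq:Psi} at $t=0$, we have $\im\Psi_k=\gamma(Z_k)+O(\delta_k^{3/4})$ on $S_k$. Since $|e_k|\le\delta_k^{1/2}$, adding the two formulas proves \eqref{eq:defect}.

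Finally, \eqref{eq:jetdefs}, \eqref{eq:R}, and \eqref{eq:Psi} give
\[
\Omega_k=\tau_k+y_{k,0}-i(\vartheta_k+Y_k)+O(\delta_k)+O_1(e^{(s-L_k)/2})=\tau_k-i\vartheta_k+O_1(\cE_k).
\]
In the last step we used $C\delta_k\le\delta_k^{3/4}$. With \eqref{eq:J}, this proves \eqref{eq:jetderivative}.
\end{proof}

\subsection{The fixed point}

We define a new element by
\begin{align}
\bc(z_0)+X^\new&=\Bigl(1-\sum_k\chi_k\Bigr)\bc(z)+\sum_k\chi_k\,\bc(z(\zeta_k^*)),\label{eq:Xnew}\\
\xi_k^\new&=\xi_k-d_k,\qquad
e_k^\new=\frac{Z_k-\tilde z_k(L_k)}{|z_0(p_k^0)|},\notag\\
n_k^\new(\sigma)&=-\im\bigl[\cR_k(p_k+\epsilon_k\cos\sigma)-\cR_k(p_k)\bigr],\notag\\
y_{k,\sigma}^\new(t)&=\tfrac12\log\im\tilde z_k(L_kt+i\sigma)-\tau_k(t)-\frac\sigma{L_k}\vartheta_k'(t).\notag
\end{align}
The sums in \eqref{eq:Xnew} include the inactive indices.

\begin{proposition}\label{prop:fixed}
The constants $j,A,K,R$ can be chosen so that this map sends $\cK$ into itself and has a fixed point.
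\end{proposition}

\begin{proof}
\emph{Step 1: the large scale component.}
By Lemmas~\ref{lem:B}, \ref{lem:potential}, and \ref{lem:jet}, together with \eqref{eq:Ustar},
\begin{equation}\label{eq:zprime}
|z'/z_0'-1|\le C_0\omega\ \text{ in }U^\circ,\qquad|z'|\le C_1|z_0'|\ \text{ in }U^*.
\end{equation}
Let $\mathsf X=z/z_0-1$. Integrating along rays to infinity, which stay in $U^\circ$, we obtain
\[
|\mathsf X|\le C_0\omega/j,\qquad|(\zeta^j\mathsf X)'|\le C_0|\zeta|^{-3/2}\qquad\text{in }U^\circ .
\]
Since $\min\{d,1/j\}\le(d/j)^{1/2}$ for $d\ge0$, it follows that $\|\mathsf X\|\le C_0j^{-1/2}$ on $U^\circ$.

For real $\zeta$, put $\tilde\zeta=\zeta$ if $\zeta<0$ and $\tilde\zeta=\zeta\exp(i\delta^{1/2})$ if $\zeta>0$. By \eqref{eq:composition}, the function
\[
X^\circ(\zeta)=\bc\bigl(z_0(\zeta)(1+\mathsf X(\tilde\zeta))\bigr)-\bc(z_0(\zeta))
\]
satisfies $\|X^\circ\|\le C_0j^{-1/2}$. Nearby points of $U^*$ can be joined in $U^*$ by paths of length comparable to their distance. The second bound in \eqref{eq:zprime} therefore gives
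\begin{equation}\label{eq:zclose}
z=z_0(1+O_1(\omega))\quad\text{in }U^*,
\end{equation}
and also
\[
|X^\new-X^\circ|\le C_1\delta^{1/2},\qquad|(X^\new-X^\circ)'|\le C_1/|\zeta| .
\]
Interpolating, $\|X^\new-X^\circ\|\le C_1R^{j+1/2-M/4}$. We fix $j$ so that $\|X^\circ\|\le1/2$. Then $\|X^\new\|\le1$ for large $R$.

\emph{Step 2: the jets.}
Since $q_kL_k=\phi_k$, integration of \eqref{eq:jetderivative} and \eqref{eq:parabola} give
\begin{equation}\label{eq:jetposition}
|\tilde z_k(L_kt+i\sigma)-\Pi_k(t)|\le C_1|z_0(p_k^0)|\bigl(K^{-1}\delta_k^{3/4}e^{Kt}+\delta_k\bigr).
\end{equation}
Hence $|y_{k,0}^\new(t)|\le C_1(K^{-1}\delta_k^{3/4}e^{Kt}+\delta_k)$. Also, $\Lip y_{k,\sigma}^\new\le C_1$ by \eqref{eq:jetderivative}. Integrating across the jet and using \eqref{eq:parabola}, we find
\[
\frac12\log\frac{\im\tilde z_k(L_kt+i\pi)}{\im\tilde z_k(L_kt)}
=\int_0^\pi\frac{\re\tilde z_k'}{2\im\tilde z_k}\,d\sigma
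=\frac\pi{L_k}\vartheta_k'(t)+O_1(\delta_k\cE_k(t)).
\]
Thus $|y_{k,\pi}^\new-y_{k,0}^\new|\le C_1\delta_k\cE_k$. Moreover,
\[
\cE_k\le2,\qquad\int_0^t\cE_k\le K^{-1}\delta_k^{3/4}e^{Kt}+C_1\delta_k .
\]
The constants $C_1$ do not depend on $A$ or $K$. So \eqref{eq:y} holds for the new functions if $A$ and $K$ are large, and then $R$ is large.

By \eqref{eq:jetposition}, \eqref{eq:defect}, and \eqref{eq:R},
\[
|e_k^\new|\le C\delta_k^{3/4},\qquad|\xi_k^\new|\le C\delta_k^{1/2},\qquad\|n_k^\new\|_{C^{1/2}}\le C_1(\epsilon_k/h_k)^{1/2}.
\]
For large $R$ these are within the bounds that define $\cK$.

\emph{Step 3: continuity.}
On bounded sets in $C^{1/2}$, uniform convergence implies convergence in $C^{1/4}$. The operators $\cS_N$ and the solution operator of Lemma~\ref{lem:strip} are locally continuous in that norm. The tails of all integrals and sums above are bounded uniformly on $\cK$ and tend to zero. Consequently $F_1$, $p_k$, $q_k$, $L_k$, $\Psi_k$, $\cR_k$, $\tilde z_k$, and $z$ depend continuously on the element of $\cK$, in this order. So does each component of the new element. The Schauder--Tychonoff theorem gives a fixed point.
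\end{proof}

From now on we work with a fixed point. We call the \emph{free set} the set of real $\zeta$ with $|\zeta|>6R$ that lie in no $S_k$.

\begin{proposition}\label{prop:solution}
On the free set, $fz'$ is real and nonzero, and $|f|^2=\im z$. For active $k$, we have $z=\tilde z_k$ in the region $s\le L_k$. On $S_k$, the continuous argument $\arg f=\Theta-\gamma_0+\im F$ equals $k\pi$, and $z$ maps $S_k$ onto a segment of the imaginary axis, with $\im z$ strictly decreasing in $\zeta$.
\end{proposition}

\begin{proof}
The function $fz'=W$ is real and nonzero on the free set by construction. The equations $n_k^\new=n_k$ and $\xi_k^\new=\xi_k$ show that $\im(\Psi_k+\cR_k)$ is constant on $S_k$ and that the constant $d_k$ is zero. This is the assertion about $\arg f$.

By \eqref{eq:Xnew}, $Z\equiv z(\zeta_k^*)$ on $Q_k(1/2)\cap\R$. The equation $e_k^\new=e_k$ gives $\tilde z_k(L_k)=Z(p_k^0)=z(\zeta_k^*)$. The equation for $y_{k,\sigma}$ says that $T_{k,\sigma}(t)=\frac12\log\im\tilde z_k(L_kt+i\sigma)$. By \eqref{eq:profile} and \eqref{eq:fz},
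\begin{equation}\label{eq:modulus}
\log|f|=\tfrac12\log\im Z+\sum_k\re\Psi_k\qquad\text{for real }\zeta\text{ with }|\zeta|\ge4R .
\end{equation}
Hence $\re\cR_k(p_k)=\frac12\log\im z(\zeta_k^*)=T_{k,0}(1)$, and \eqref{eq:jetdefs} gives $(-1)^kf=e^{\Omega_k}$. Thus $z$ and $\tilde z_k$ have the same derivative in $\varpi$ and agree at $\varpi=L_k$, so they coincide.

On $S_k$ we have $J_ke^{-\Omega_k}>0$. Therefore $\tilde z_k(i\sigma)$ is imaginary, and its imaginary part increases with $\sigma$, that is, decreases with $\zeta$.

Finally, write $T=\frac12\log\im z$. On the free set, \eqref{eq:Xnew} and \eqref{eq:modulus} give
\[
\log|f|=\Bigl(1-\sum_k\chi_k\Bigr)T+\sum_k\chi_kT(\zeta_k^*)+\sum_k\chi_k\bigl(T-T(\zeta_k^*)\bigr)=T .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:I}}\label{sec:proofI}

By \eqref{eq:zclose} and \eqref{eq:jetposition}, we have $\im z\asymp|z|\asymp|z_0|$ throughout $U_{6R}$. By \eqref{eq:fz}, $z'$ has no zeros or poles in its interior. The functions $z$ and $f$ extend across $S_k$ by the reflection
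\[
z(-\bar\varpi)=-\overline{z(\varpi)},\qquad f(-\bar\varpi)=\overline{f(\varpi)} .
\]
They are therefore holomorphic on the surface obtained by gluing two copies of $U_{6R}$ along the intervals $S_k$. In the coordinate $\varpi$, the endpoints of $S_k$ are ordinary boundary points of this surface.

Up to the free part of its boundary, $f$ is of class $C^{1/2}$ and $z$ is of class $C^{1,1/2}$, and $f$ and $dz$ do not vanish there. The relations $\log|f|=\frac12\log\im z$ and $z'=W/f$ improve the regularity by one derivative at a time. Hence $f$ and $z$ are smooth up to this boundary.

\begin{lemma}[Positivity of the pressure]\label{lem:pressure}
Let $r\ge10R$ be the midpoint of two consecutive points $p_k^0$. Then $V=\log|f|-\frac12\log\im z$ is negative in the interior of the doubled region $|\zeta|>r$. Its inward normal derivative is negative on the free boundary, including the endpoints of the intervals $S_k$.
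\end{lemma}

\begin{proof}
We first show that $V\le0$ on the semicircle $|\zeta|=r$, which lies in $U^*$. Write $V=\log|\cB/b|+V_0+V_1$, where
\[
V_0=\frac12\log\frac{\sin\theta_0}{\sin\arg z_0},\qquad V_1=\re F-\frac12\log\frac{\im z}{\im z_0}.
\]
The function $V_1$ vanishes on the free set and is $O_1(\omega)$ in $U^*$. By \eqref{eq:zprime}, $|\Delta V_1|\le C_1|\zeta|^{-2}$ in $U^*$ and $|\Delta V_1|\le C_1\omega|\zeta|^{-2}$ in $U^\circ$. We apply the boundary gradient estimate in a half disk of radius comparable to $r\delta$ about $r$, and in one of radius $r/2$ about $-r$. On the semicircle, this gives
\[
|V_1|\le C_1\omega\min\{1,\ \delta^{-1}\arg\zeta,\ \pi-\arg\zeta\}.
\]
If $\arg\zeta\le\delta^{1/2}$, then $V_0-\log|b|\le C_0\arg\zeta$, and Lemma~\ref{lem:B}(iii) gives $V\le0$. If $\arg\zeta\ge\delta^{1/2}$, then $V_0\le-c_1(\pi-\arg\zeta)$ and $\bigl|\log|\cB/b|\bigr|\le C_1\delta(\pi-\arg\zeta)$ by Lemma~\ref{lem:B}(i). Again $V\le0$.

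The same holds on every larger semicircle of this type. On the doubled surface $V$ is subharmonic, since $\log|f|$ is subharmonic and
\[
\Delta\bigl(-\tfrac12\log\im z\bigr)=\frac{|z'|^2}{2(\im z)^2}>0 .
\]
It vanishes on the free boundary. The strong maximum principle between two semicircles and Hopf's lemma complete the proof.
\end{proof}

We fix such an $r$.

\begin{lemma}[Embeddedness of the boundary]\label{lem:embedded}
The map $z$ sends $[r,\infty)$ into the sector $\theta_1-O_1(\omega)\le\arg z\le\pi/2$, with $\re z>0$ on the free set. The apex depth $a(z)$ from \eqref{eq:foliation} is strictly decreasing along $[r,\infty)$.
\end{lemma}

\begin{proof}
The location of the image follows from \eqref{eq:zclose} and \eqref{eq:jetposition}, except for the sign of $\re z$ in the half $t\le1/2$ of a jet. There $\re z=0$ at $s=0$, and $\re\tilde z_k'>0$ by \eqref{eq:jetderivative}, since $0\le\vartheta_k<\pi/4$. In particular, the image lies in the domain of the coordinates \eqref{eq:foliation}.

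On $S_k$ we have $a=\im z$, which decreases. Consider the arc that is the image of the gap between $S_k$ and $S_{k+1}$. On this gap $W$ has the sign $(-1)^k$. The tangent angle of the arc is therefore $\varphi=k\pi-\arg f$. By Proposition~\ref{prop:solution}, it starts at $0$ and ends at $-\pi$. The Cauchy--Riemann equations for $\log f$ give
\[
\frac{d\varphi}{|dz|}=\frac{\cos\varphi}{2x_2}+\partial_nV<\frac{\cos\varphi}{2x_2},
\]
where $\partial_n$ is the inward normal derivative in the $z$ plane. Wherever $\varphi-\gamma(z)\in\pi\mathbb Z$, the arc is tangent to a leaf, and $d\gamma/|dz|=\cos\varphi/(2x_2)$. Thus $\varphi-\gamma$ has negative derivative at every such point, the endpoints included. It starts at $0$ and ends at $-\pi$, so it lies in $(-\pi,0)$ on the open arc. Since $da/|dz|$ has the sign of $\sin(\varphi-\gamma)$, the function $a$ is strictly decreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
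\emph{Step 1: injectivity.}
By \eqref{eq:zprime}, the image of $(-\infty,-r]$ is an arc along which $|z|$ is monotone. It is $C^1$ up to the origin and tangent there to the ray $\arg z=\theta_0$. It is disjoint from the image of $[r,\infty)$, which is a simple arc by Lemma~\ref{lem:embedded}. Together with the origin, these two arcs form a simple arc $\Gamma\subset\{x_1\ge0\}$.

The image of the semicircle $|\zeta|=r$ lies in a half plane $\{x_2>c\}$ with $c>0$. We join the ends of $\Gamma$ inside this half plane as follows. From $z(r)$ we move vertically to greater depth, which increases $a$. From $z(-r)$ we move radially outward. We connect the two segments by a large circular arc. This produces a Jordan curve $\widehat\Gamma\subset\{x_1\ge0\}$.

The map $z$ is continuous on $U_r\cup\{\infty\}$, and the half plane $\{x_2>c\}$ is convex. By the argument principle, the number of preimages of a point of $\{x_2<c\}\setminus\Gamma$ is the winding number of $\widehat\Gamma$ about that point. It is therefore zero outside $\widehat\Gamma$ and one inside. Since $z$ is open, no interior point of $U_r$ is sent to $\Gamma\cap\{x_2<c\}$. Hence $z^{-1}$ is a conformal map on the part $D^+$ of the inside of $\widehat\Gamma$ where $x_2<c$, and $D^+\subset\{x_1>0\}$.

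\emph{Step 2: the flow.}
Take the union of $D^+$, its mirror image, and the open segments $z(\operatorname{int}S_k)$. Fix $r_0<c$, and let $D$ be the component of its intersection with $B_{r_0}$ that contains all its points close to the origin. Such a component exists because $U_{r'}$ is connected and its image shrinks to the origin as $r'\to\infty$.

Let $w$ be the primitive of $W$ that tends to zero along the negative axis. Set $u=\im w\circ z^{-1}$ in $D^+$. Then $u_{x_2}+iu_{x_1}=f$. Since $f$ is real on the segments $z(S_k)$, the even extension of $u$ is harmonic in $D$. Proposition~\ref{prop:solution} gives \eqref{eq:problem}. Lemma~\ref{lem:pressure} gives (iv), and hence $\nabla u\to0$ at the origin. Thus $(D,u)$ is a steady flow.

The image of the negative axis and its reflection form a symmetric crest of angle $\pi-2\theta_0=\alpha$. The image of each gap and its reflection form a smooth Jordan curve. These curves are disjoint, because the ranges of $a$ on them are disjoint, and they shrink to the origin. A smooth curve on which a harmonic function is constant and has a gradient of positive analytic modulus is itself analytic \cite{KN77}. This proves (i) and (ii). Near the origin, $D$ contains every closed subsector of $\theta_0<\arg z<\theta_1$, so the crest has positive density.

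\emph{Step 3: the sign of $u$.}
We have $u=0$ on the surface, since $W$ is real on the negative axis. In $U^\circ$,
\[
\frac{\partial u}{\partial\arg\zeta}=\re(\zeta W)=-\nu\re\bigl(f_0z_0(1+O_1(\omega))\bigr)\le-c_1|z_0|^{3/2},
\]
because $0\le\arg(f_0z_0)\le3\pi\nu/2<\pi/2$. Hence $u>0$ in $U^\circ$ off the negative axis, and $u\ge c_1|z_0|^{3/2}$ on the curve $\arg\zeta=\delta^{1/2}$. Between this curve and the positive axis, $u$ changes by $O_1(\delta^{1/2}|z_0|^{3/2})$ within $U^*$. It is constant along the sides of each jet, and it changes by $O_1(q_k)$ across the jet by \eqref{eq:J}. This proves (iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:II}}

Let $(D,u)$ be a steady flow with a crest with directions $\theta_\pm$. Its momentum flux tensor is
\[
\Sigma=(v\otimes v+PI)\chi_D,\qquad P=\tfrac12(x_2-|v|^2).
\]
The boundary conditions give $\Sigma\mathbf n=0$ on $\partial D$. Hence, in the sense of distributions in $B_{r_0}\setminus\{0\}$,
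\begin{equation}\label{eq:momentum}
\diver\Sigma=\tfrac12\chi_D\,(0,1),\qquad\tr\Sigma=x_2\chi_D .
\end{equation}

\begin{lemma}[Averaging over scales]\label{lem:average}
Along a sequence $T\to\infty$, the averages
\[
\frac1T\int_T^{2T}e^t\,\Sigma(e^{-t}x)\,dt,\qquad\frac1T\int_T^{2T}\chi_D(e^{-t}x)\,dt
\]
converge weakly-$*$ in $L^\infty_{\rm loc}(\R^2)$ to limits $\bar\Sigma$ and $\rho$. These are homogeneous of degrees $1$ and $0$ and vanish outside the sector $\theta_-\le\arg z\le\theta_+$. The matrix $\bar\Sigma$ is positive semidefinite, and
\begin{equation}\label{eq:averaged}
\diver\bar\Sigma=\tfrac12\rho\,(0,1),\qquad\tr\bar\Sigma=x_2\rho\qquad\text{in }\R^2\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
As in \cite{DYZ26}, the function $(|\nabla u|^2-x_2)^+\chi_D$ is continuous and subharmonic. Near the origin it vanishes outside a vertical sector of opening less than $\pi$. Comparison with a multiple of $\re(-iz)^\mu$ in that sector, with $\mu>1$ close to $1$, shows that it is $O(|x|^\mu)$. Thus $|\Sigma|\le C|x|$ and $\Sigma\ge-o(|x|)I$. This gives compactness and positivity. The equations \eqref{eq:momentum} are linear and invariant under the rescaling, so they pass to the limit. A fixed dilation, with the corresponding normalization, changes the averages locally by $O(1/T)$. This gives homogeneity.
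\end{proof}

In the two arguments below, $\eta\in C_c^\infty(\R)$ is nonnegative and has integral $1$.

\begin{proof}[Proof of Theorem~\ref{thm:II}\,\textup{(i)}]
Set $\Phi=\bar\Sigma_{11}-\bar\Sigma_{22}-2i\bar\Sigma_{12}$. Then \eqref{eq:averaged} gives the Hopf differential equation
\[
\partial_{\bar z}\Phi=-x_2\,\partial_z\rho ;
\]
compare \cite[Lemma~3.1]{DYZ26}. We test it with $z^{-2}\eta(\log|z|)$. The terms containing $\eta'$ integrate to zero by homogeneity, so $\int\rho\,\eta\,\partial_z(x_2z^{-2})\,dx=0$. In polar coordinates, this is the moment identity
\begin{equation}\label{eq:moment}
\int_0^\pi\rho(\theta)\bigl(2e^{-4i\theta}-e^{-2i\theta}\bigr)\,d\theta=0 .
\end{equation}
Under the hypothesis of (i), $\rho$ is the characteristic function of $(\theta_-,\theta_+)$. The kernel in \eqref{eq:moment} has the primitive $e^{-3i\theta}\sin\theta$. Thus $\sin\theta_+=\sin\theta_-$ and $e^{3i(\theta_+-\theta_-)}=1$. This forces $\theta_-=\pi/6$ and $\theta_+=5\pi/6$.
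\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:II}\,\textup{(ii)}]
Suppose that $\max|\theta_\pm-\pi/2|\le\alpha_*/2$. In the coordinates \eqref{eq:foliation}, $\bar\Sigma$ is then supported in $|\lambda|\le\lambda_*$. For vector fields $\mathbf Y$ with compact support away from the origin, \eqref{eq:averaged} reads
\begin{equation}\label{eq:test}
\int\bar\Sigma:\mathcal L\mathbf Y\,dx=0,\qquad
\mathcal L\mathbf Y=\tfrac12(D\mathbf Y+D\mathbf Y^{\mathsf T})+\frac{Y_2}{2x_2}I .
\end{equation}
The unit tangent and normal of the leaves are
\[
\mathbf t=\frac{(1,\lambda)}{\sqrt{1+\lambda^2}},\qquad \mathbf m=\frac{(-\lambda,1)}{\sqrt{1+\lambda^2}} .
\]
We have $\partial_\lambda\mathbf m=-\mathbf t/(1+\lambda^2)$, $dx=2a(1-\lambda^2)\,da\,d\lambda$, and
\[
\partial_{\mathbf t}=\frac{\partial_\lambda}{2a\sqrt{1+\lambda^2}},\qquad
\partial_{\mathbf m}=\frac{\sqrt{1+\lambda^2}}{1-\lambda^2}\Bigl(\partial_a-\frac{\lambda(3+\lambda^2)}{2a(1+\lambda^2)}\,\partial_\lambda\Bigr).
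\]
Consider the field
\[
\mathbf Y_*=y\,\mathbf m,\qquad y=-\frac{1-\lambda^2}{a^2\sqrt{1+\lambda^2}},\qquad
\frac{\partial_\lambda y}{y}=-\frac{\lambda(3+\lambda^2)}{1-\lambda^4}.
\]
The formulas above give
\begin{gather*}
\mathbf t\cdot\partial_{\mathbf t}\mathbf Y_*=-\frac{y}{2a(1+\lambda^2)^{3/2}}=-\frac{(\mathbf Y_*)_2}{2x_2},\qquad
\mathbf m\cdot\partial_{\mathbf t}\mathbf Y_*+\mathbf t\cdot\partial_{\mathbf m}\mathbf Y_*=0,\\
\partial_{\mathbf m}y+\frac{(\mathbf Y_*)_2}{2x_2}
=y\,\frac{-4(1+\lambda^2)^2(1-\lambda^2)+\lambda^2(3+\lambda^2)^2+(1-\lambda^2)^2}{2a(1+\lambda^2)^{3/2}(1-\lambda^2)^2}.
\end{gather*}
The last numerator equals $(1+\lambda^2)(5\lambda^4+6\lambda^2-3)$. Therefore
\begin{equation}\label{eq:calibration}
\mathcal L\mathbf Y_*=\frac{3-6\lambda^2-5\lambda^4}{2a^3(1-\lambda^4)}\;\mathbf m\otimes\mathbf m ,
\end{equation}
and the coefficient is positive for $|\lambda|<\lambda_*$.

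Apply \eqref{eq:test} to $\eta(\log a)\mathbf Y_*$, cut off in $\lambda$ outside the support of $\bar\Sigma$. The term containing $\eta'$ again vanishes by homogeneity. Since $\bar\Sigma\ge0$, formula \eqref{eq:calibration} gives $\bar\Sigma\mathbf m=0$ almost everywhere. Hence $\bar\Sigma=x_2\rho\,\mathbf t\otimes\mathbf t$.

Now take $\mathbf Y=\varphi\,\mathbf t/\sqrt{x_2}$, where $\varphi$ is smooth and compactly supported in $\{a>0,\ |\lambda|<1\}$. Then $\mathbf t\cdot(\mathcal L\mathbf Y)\mathbf t=\partial_{\mathbf t}\varphi/\sqrt{x_2}$, and \eqref{eq:test} becomes
\[
\iint\rho\,(1-\lambda^2)\sqrt a\;\partial_\lambda\varphi\,da\,d\lambda=0 .
\]
Thus $(1-\lambda^2)\rho$ is constant for $|\lambda|<1$. It vanishes for $|\lambda|>\lambda_*$, so $\rho\equiv0$. On the other hand,
\[
\int_{B_1}\rho\,dx\ge\liminf_{r\to0}r^{-2}|D\cap B_r|>0 .
\]
This contradiction proves (ii). The last assertion of Theorem~\ref{thm:II} follows from (ii) and Theorem~\ref{thm:I}.
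\end{proof}

\appendix
\section{Estimates for the linear problems}\label{app:linear}

We use Privalov's theorem in the following form. If the real part of a holomorphic function in a half disk is bounded, and is of class $C^{1/2}$ on the diameter, then the function is of class $C^{1/2}$ in the concentric half disk of half the radius. Its seminorm there is controlled by these two bounds. The analogous statement holds in a disk with $C^{1/2}$ boundary data.

\begin{proof}[Proof of Lemma~\ref{lem:schwarz}]
For (i), note that $\zeta^j\cS_j\varphi=\cS_0\hat\varphi$. The estimate therefore does not involve $j$. Fix $\varrho\ge R$ and consider $|\zeta|$ comparable to $\varrho$. Split $\hat\varphi$ smoothly into a part supported in $\varrho/10\le|s|\le10\varrho$ and a remainder. Privalov's theorem, after rescaling, handles the first part. For the remainder, the bound $|\hat\varphi(s)|\le\|\varphi\||s|^{-1/2}$ shows that the integral is $O(\|\varphi\|\varrho^{-1/2})$ and that its derivative is $O(\|\varphi\|\varrho^{-3/2})$, with absolute constants.

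For (ii), the terms $\varphi_l$ with $\zeta\notin Q_l(2)$ contribute at most
\begin{align*}
C_1|\zeta|^{-N}\sum_l\frac{h_l\,(p_l^0)^{-1/2}}{|\zeta-p_l^0|+h_l}
&\le C_1|\zeta|^{-N}\int_{R/2}^\infty\frac{s^{-1/2}\,ds}{|\zeta-s|+s^{1-M}}\\
&\le C_1|\zeta|^{-N-1/2}\log|\zeta| .
\end{align*}
For $\zeta\in Q_k(3)$, the kernel of $\cS_N-\cS_0$ on the support of $\varphi_k$ is a constant multiple of $((s/\zeta)^N-1)/(s-\zeta)$. This is holomorphic in $\zeta$ and is $O_1(1/|\zeta|)$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:strip}]
Extend $\ell_0,\ell_\pi$ evenly in $s$, and let $U$ be their bounded harmonic extension to the full strip. It is even in $s$ and decays exponentially. Let $\widetilde U$ be the conjugate that tends to zero as $s\to+\infty$. Then $\widetilde U$ is constant on $s=0$.

The Poisson kernel of the strip decays exponentially. Hence $|U-\ell_0(s_0)|\le C_0\varepsilon$ for $|s-s_0|\le2$. By Privalov's theorem, $\widetilde U$ oscillates by at most $C_0\varepsilon$ on each cross section. The Cauchy--Riemann equations give
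\[
\frac d{ds}\int_0^\pi\widetilde U\,d\sigma=-(\ell_\pi-\ell_0).
\]
Thus $U+i\widetilde U$ satisfies the asserted estimate.

Let $c_l$ be the cosine coefficients of $n$. The function $i\sum_{l\ge1}c_le^{-l(s+i\sigma)}$ has zero real part on both sides. On $s=0$ its imaginary part is $n$ minus its mean. By Privalov's theorem in the disk, its $C^{1/2}$ norm is at most $C_0\varepsilon$. Adding it to $U+i\widetilde U$ gives $\Psi$. Uniqueness follows by reflection across $s=0$ and the maximum principle.
\end{proof}

\end{document}
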